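\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Endpoint bounds along convex curves]{Endpoint bounds for convolution and restricted X-ray transforms along convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be a continuous curve in $\R^d$ that meets each hyperplane at most $d+1$ times. We show that convolution with a measure on $\gamma$ satisfies the strong type endpoint $L^p\to L^q$ estimate if and only if the measure satisfies Oberlin's convex set condition. If $\gamma$ is $C^d$, then affine arclength does so, with a constant depending only on $d$. We also characterize the endpoint estimate for restricted X-ray transforms, and determine the order of the norms of certain fractional integrals along monomial-like curves.
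\end{abstract}

\maketitle

\section{Introduction}

Convolution with a measure on a curve in $\R^d$ improves integrability by an amount that is limited by the torsion. Christ \cite{Ch} proved the restricted weak type endpoint estimate for the moment curve, and Tao and Wright \cite{TW} treated general smooth families of curves up to endpoints. Drury \cite{Dr} proposed that affine arclength should compensate exactly for degenerate torsion. This leads one to look for endpoint estimates whose constants do not depend on the curve. Oscillating curves are counterexamples, so some geometric hypothesis is needed.

For polynomial curves, strong type estimates with constants depending on the degree are proved in \cite{O02,DLW,St}, and in \cite{DSx} for the restricted X-ray transform. See \cite{CDSS,G22} for general algebraic settings. In the plane, Oberlin \cite{O99} proved a uniform $L^{3/2,1}\to L^3$ bound, and the strong type bound for smooth curves of bounded multiplicity follows from work of Gressman \cite{G13}. Fraccaroli \cite{Fr} has proved the companion Fourier restriction theorem for arbitrary convex plane curves.

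For non-algebraic curves in higher dimensions, the closest work is that of Dendrinos and Stovall \cite{DS}, which extends results of Oberlin \cite{O10}. They obtain uniform restricted weak type bounds when certain ratios of torsions are log-concave, and strong type bounds for monomial-like curves with constants depending on the exponents. They ask whether this dependence is necessary, and whether strong type bounds hold for flat curves.

We prove the strong type estimate for every convex curve in every dimension. There is no log-concavity or monotonicity hypothesis, and the constant depends only on $d$. For general measures on the curve, no differentiability is needed either, and the result is a characterization.

\section{Results and methods}

Let $d\ge2$, let $I$ be an interval, and put
\[
\sigma=\tfrac2{d(d+1)},\quad (p_d,q_d)=\bigl(\tfrac{d+1}2,\tfrac{d(d+1)}{2(d-1)}\bigr),\quad (r_d,s_d)=\bigl(\tfrac{(d+1)(d+2)}{d^2+d+2},\tfrac{d+2}d\bigr).
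\]
For $\gamma\in C^d_{\rm loc}(I;\R^d)$ let $L^j_\gamma=\det(\gamma_i^{(k)})_{1\le i,k\le j}$ and $L_\gamma=L_\gamma^d$. Affine arclength is $\lambda_\gamma\,dt$, where $\lambda_\gamma=|L_\gamma|^\sigma$, and
\[
T_\gamma f(x)=\int_If(x-\gamma(t))\lambda_\gamma(t)\,dt .
\]
For a positive Borel measure $\mu$ on $\R^d$, let $\|\mu\|_*$ be the norm of $f\mapsto\mu*f$ from $L^{p_d}$ to $L^{q_d}$, and let
\[
[\mu]=\sup\{\mu(K)|K|^{-\sigma}:K\subset\R^d\text{ a convex body}\}.
\]
Finiteness of $[\mu]$ is Oberlin's condition \cite{O03}. Since $\mu*\chi_{K-K}\ge\mu(K)$ on $K$ and $p_d^{-1}-q_d^{-1}=\sigma$, we always have
\begin{equation}\label{E:nec}
[\mu]\lesssim\|\mu\|_*.
\end{equation}

\subsection{Convex curves}
A continuous curve $\gamma:I\to\R^d$ is \emph{$k$-crossing} if $\#\gamma^{-1}(H)\le k$ for every hyperplane $H$. It is \emph{convex} if it is $d$-crossing.

\begin{theorem}\label{T:main}
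Let $\gamma:I\to\R^d$ be continuous and $(d+1)$-crossing.

\emph{(i)} For every positive Borel measure $\mu$ on $I$,
\[
\|\gamma_*\mu\|_*\sim[\gamma_*\mu]\sim\sup_{I'}\frac{\mu(I')}{|\ch\gamma(I')|^{\sigma}},
\]
where $I'$ runs over the nondegenerate compact subintervals of $I$.

\emph{(ii)} If $\gamma\in C^d_{\rm loc}$, then $\|T_\gamma f\|_{q_d}\lesssim\|f\|_{p_d}$.

\noindent The implicit constants depend only on $d$.
\end{theorem}

Here $\ch$ denotes the convex hull. Thus the necessary condition (2.3) of \cite{DS} is sufficient for these curves. Duality and interpolation give the whole critical segment of exponents. For curves given by formulas, the following version is convenient.

\begin{corollary}\label{C:zeros}
Let $\gamma\in C^d_{\rm loc}(I;\R^d)$, and suppose that the zero set of each $L^j_\gamma$, $1\le j\le d$, has at most $N$ components. Then $\|T_\gamma f\|_{q_d}\lesssim(N+1)\|f\|_{p_d}$.
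\end{corollary}

This upgrades the convolution estimate of \cite[Theorem 2.1]{DS} to strong type and removes its log-concavity hypotheses. It applies uniformly to any family of $C^d$ curves definable in an o-minimal structure. In particular, it covers the flat curve $e^{-1/t}(1,t,\dots,t^{d-1})$, $t>0$, and all real monomial curves on $(0,\infty)$ with a single constant.

In the plane, the crossing number $3$ in Theorem \ref{T:main}(i) cannot be raised to $4$; see Section \ref{S:gi}. We have not determined the largest admissible crossing number when $d\ge3$. Nor do we know whether (ii) holds under a mere bound on the number of sign changes of the functions $v\cdot\gamma'$, $v\in\R^d$.

The proof has three parts. First, we run Christ's method of refinements \cite{Ch} as a random walk, with the parameters ordered as in \cite{DS} (where the ordering is attributed to Gressman). Together with the Hardy--Littlewood--Sobolev inequality, this turns a lower bound for a Jacobian directly into a strong type estimate. No decomposition into level sets of the functions is needed.

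Second, the usual Jacobian bound can fail for a convex curve, so we color the parameter interval according to the sizes of certain ratios of torsions. The bound holds on each color class, after a change of variable adapted to the class. For points of different colors it holds with a loss that is polynomial in the densities of the classes and a gain that is exponential in the difference of the colors. The classes are then recombined using $p_d<q_d$, in the spirit of \cite{ChQ}.

Third, we approximate a rough convex curve by rational curves, without losing affine length.

\subsection{The restricted X-ray transform}
Let $Xf(x,y)=\int_\R f(s,x+sy)\,ds$ for $x,y\in\R^d$. For this operator, Oberlin's condition suffices with no hypothesis on the set of directions.

\begin{theorem}\label{T:xray}
For every positive Borel measure $\mu$ on $\R^d$, the norm of $X$ from $L^{r_d}(\R^{1+d})$ to $L^{s_d}(dx\,d\mu(y))$ is comparable to $[\mu]^{1/s_d}$.
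\end{theorem}

By \eqref{E:nec}, this gives the strong type form of the X-ray estimate in \cite[Theorem 2.1]{DS} for all the curves in Theorem \ref{T:main}(ii) and Corollary \ref{C:zeros}. Theorem \ref{T:xray} is a short consequence of Guth's multilinear Kakeya theorem, and the method of deduction is Gressman's \cite{G13,G22}. That method uses the fact that lines are algebraic, so it is not available for Theorem \ref{T:main}.

\subsection{Monomial-like curves}
Let $a_1<\dots<a_d$ be nonzero reals, and let $\gamma(t)=(t^{a_i}\psi_i(t))_{i=1}^d$ for small $t>0$. Assume that the $\psi_i$ are $C^d$, have finite nonzero limits at $0$, and satisfy $t^k\psi_i^{(k)}(t)\to0$ as $t\to0$ for $1\le k\le d$. Set
\[
T^\theta_\gamma f(x)=\int_0^\delta f(x-\gamma(t))\lambda_\gamma(t)^\theta t^{\theta-1}\,dt .
\]

\begin{theorem}\label{T:mono}
There is $\delta=\delta_\gamma>0$ such that, for $0<\theta\le1$,
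\[
\|T_\gamma^\theta\|_{L^{p_d/\theta}\to L^{q_d/\theta}}\sim_{d,\theta}(a_d-a_1)^{\theta-1}.
\]
\end{theorem}

This sharpens \cite[Theorem 2.3]{DS} and answers the question raised after it. If we normalize so that $|\sum a_i|=1$, the norm is comparable to the power $1-\theta$ of the ratio $|\sum a_i|/(a_d-a_1)$. So dependence on this ratio is absent when $\theta=1$ and unavoidable when $\theta<1$.

\subsection*{Notation}
The constants $c$, $C$, and those implicit in $\lesssim$ and $\sim$, depend only on $d$ unless otherwise indicated. We write $V(u)=\prod_{i<j}|u_i-u_j|$ and $J_\gamma(t)=\det(\gamma'(t_1),\dots,\gamma'(t_d))$.

\section{Strong type bounds}\label{S:strong}

The heart of Theorem \ref{T:main} is the following special case.

\begin{proposition}\label{P:smooth}
Let $I$ be compact and $\gamma\in C^d(I;\R^d)$. If $L^1_\gamma,\dots,L^d_\gamma$ have no zeros, then $\|T_\gamma f\|_{q_d}\lesssim\|f\|_{p_d}$.
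\end{proposition}

Until colors are introduced, we assume only that $I$ is compact, that $L_\gamma$ has no zeros, and that $J_\gamma(t)\ne0$ whenever the $t_i$ are distinct. The last property follows from the hypotheses of the proposition by \eqref{E:J} below.

An \emph{edge} is a point $e=(x,t)\in\R^d\times I$. Its two \emph{vertices} are $x$ and $y=x-\gamma(t)$, which we regard as lying in separate copies of $\R^d$. Let $P$ be a probability density on edges; we use the same letter for the corresponding measure. Define
\begin{gather*}
P_X(x)=\int_IP(x,t)\,dt,\qquad P_Y(y)=\int_IP(y+\gamma(t),t)\,dt,\\
\alpha(e)=\frac{P_X(x)}{P(e)},\qquad\beta(e)=\frac{P_Y(y)}{P(e)},\qquad
\D(e)=|L_\gamma(t)|\,P_X(x)\,\alpha(e)^{\binom d2}\beta(e)^d .
\end{gather*}
These quantities are finite and positive $P$-almost everywhere. Our task is to bound $\D$ on a set of large probability, for the following reason.

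\begin{lemma}\label{L:reduce}
Let $0<\theta\le1$ and $f,g\ge0$, with $\|f\|_{p_d/\theta}=\|g\|_{(q_d/\theta)'}=1$. Suppose that $P=\Lambda^{-1}f(y)g(x)\lambda_\gamma(t)^\theta$ is a probability density. Then $\D^{\sigma\theta}\alpha^{1-\theta}\ge\Lambda/16$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Since $\sigma d=1/p_d$ and $\sigma(\binom d2+1)=1/q_d'$,
\[
\D^{\sigma\theta}\alpha^{1-\theta}=\Lambda\,\frac{P_Y(y)^{\theta/p_d}}{f(y)}\,\frac{P_X(x)^{1-\theta/q_d}}{g(x)} .
\]
Each of the events $P_Y<\frac14f^{p_d/\theta}$ and $P_X<\frac14g^{(q_d/\theta)'}$ has probability at most $1/4$.
\end{proof}

The density $P$ defines a random walk $z_0,e_1,z_1,\dots,e_d,z_d$, in which the edge $e_k$ has parameter $t_k$ and joins $z_{k-1}$ to $z_k$. The vertex $z_k$ is a $y$-vertex if $d-k$ is even, and an $x$-vertex otherwise. Write $P(z_k)$ for $P_Y(z_k)$ or $P_X(z_k)$ accordingly. Draw $z_0$ with density $P(z_0)$. Given the walk up to $z_k$, draw $e_{k+1}$ from $P$ conditioned on having the vertex $z_k$. Then every $e_k$ has law $P$. Moreover, $e_k$ and $e_{k+1}$ are independent and identically distributed given $z_k$.

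For a nonnegative $\omega\in L^1(I)$ with primitive $M$, put
\[
Q_\omega(t_1,\dots,t_d)=\frac{|J_\gamma(t)|}{V(M(t_1),\dots,M(t_d))}\prod_{i=1}^d\frac{\omega(t_i)^{(d-1)/2}}{|L_\gamma(t_i)|^{1/d}} .
\]
We use this only where the denominator is nonzero. The geometric inequality of \cite{DW,DS} says that $Q_1\gtrsim1$, and $Q_\omega$ is the same ratio computed in the parameter $M$.

\begin{lemma}\label{L:walk}
Suppose that $\omega(t)>0$ for $P$-almost every edge, and let $U$ be a set of edges with $P(U)\ge\eps>0$. With probability at least $c\eps^d$, all the $e_i$ lie in $U$, the $t_i$ are strictly monotone, and
\begin{align}
Q_\omega(t_1,\dots,t_d)\prod_{i=1}^d\D(e_i)^{1/d}&\le C\eps^{-C},\label{E:walk1}\\
\prod_{i=1}^d\bigl(\alpha(e_i)\omega(t_i)\bigr)^{1/d}&\le C\eps^{-C}|M(t_d)-M(t_1)|.\label{E:walk2}
\end{align}
\end{lemma}

We prove this lemma at the end of the section.

Now assume the hypotheses of Proposition \ref{P:smooth}. After changing the signs of some coordinates, all the $L_\gamma^j$ are positive. With $L^0_\gamma=L^{-1}_\gamma=1$, set
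\[
A_k=\frac{L_\gamma^{d-k-1}L_\gamma^{d-k+1}}{(L_\gamma^{d-k})^2}\quad(1\le k\le d),\qquad\text{so that}\quad L_\gamma=\prod_{k=1}^dA_k^k .
\]
Let $\nu$ be a positive continuous probability density on $I$. The \emph{color} of $t$ is
\[
\xi(t)=\bigl(\lfloor\log(A_k(t)/\nu(t))\rfloor\bigr)_{k=1}^{d-1}\in\Z^{d-1}.
\]
We give $\Z^{d-1}$ the maximum norm. Let $S_\zeta=\{\xi=\zeta\}$ and $\pi(t)=\nu(S_{\xi(t)})$, and put
\[
\kappa(t)=\inf\Bigl\{\frac{\nu(S_{\xi(t)}\cap I')}{\nu(I')}:I'\subset I\text{ an interval with endpoint }t\Bigr\}.
\]
The following geometric inequalities are proved in Section \ref{S:gi}.

\begin{proposition}\label{P:gi}
\emph{(i)} If $\omega=\nu\chi_{S_\zeta}$, then $Q_\omega\gtrsim1$ on $S_\zeta^d$.

\emph{(ii)} For all distinct $t_1,\dots,t_d\in I$,
\[
Q_\nu(t_1,\dots,t_d)\gtrsim\prod_{i=1}^d\kappa(t_i)^C\exp\Bigl(\frac1{d!}\max_{i,j}|\xi(t_i)-\xi(t_j)|\Bigr).
\]

\emph{(iii)} $\nu\{\kappa<\pi/16\}\le1/8$.
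\end{proposition}

\begin{proof}[Proof of Proposition \ref{P:smooth}]
It suffices to bound $\Lambda=\langle T_\gamma f,g\rangle$ for bounded, compactly supported $f,g\ge0$ with $\|f\|_{p_d}=\|g\|_{q_d'}=1$. By first adding to each a small multiple of the indicator of a large ball, we may assume that the continuous function
\[
\nu(t)=\Lambda^{-1}\lambda_\gamma(t)\int f(x-\gamma(t))g(x)\,dx
\]
is positive. Take $P$ as in Lemma \ref{L:reduce}, with $\theta=1$. Then $\nu$ is the density of $t$, and we use it to define the colors. With probability at least $1/2$ we have
\[
\D\ge D:=(\Lambda/16)^{1/\sigma}.
\]
We must show that $D\lesssim1$, and we may assume $D\ge1$.

If $d=2$, then $Q_{A_1}\equiv1$ by \eqref{E:J}, so \eqref{E:walk1} finishes the proof. From now on let $d\ge3$. Then both kinds of vertex occur among $z_1,\dots,z_{d-1}$.

\emph{One color at a time.} For each color $\zeta$ with $\nu(S_\zeta)>0$, let $P_\zeta$ be $P$ conditioned on $t\in S_\zeta$, and let $\D_\zeta$ be the associated function. Apply Lemma \ref{L:walk} to $P_\zeta$, with $\omega=\nu\chi_{S_\zeta}$ and $\eps=1/8$. By Proposition \ref{P:gi}(i), there is $D_0=D_0(d)$ such that $P_\zeta(\D_\zeta>D_0)<1/8$.

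For an edge $e$ of color $\zeta$, let $\pi_X(e)$ be the conditional probability of the color $\zeta$ given the $x$-vertex of $e$. Define $\pi_Y(e)$ likewise. Passing from $P$ to $P_\zeta$ multiplies $P$, $P_X$, $P_Y$ by $1/\pi$, $\pi_X/\pi$, $\pi_Y/\pi$ respectively. Hence
\[
\D_\zeta=\D\,\pi_X^{\binom d2+1}\pi_Y^d\,\pi^{-1}.
\]
Put $n=\binom d2+1+d$. Using Proposition \ref{P:gi}(iii), we find a set of edges of probability at least $\frac12-\frac18-\frac18=\frac14$ on which
\begin{equation}\label{E:good}
\D\ge D,\qquad\kappa\ge\pi/16,\qquad\min(\pi_X,\pi_Y)^n\le D_0\pi/D .
\end{equation}

\emph{Several colors.} Split this set according to the integer $j\ge1$ with $2^{-j}<\pi\le2^{1-j}$, and according to which of $\pi_X,\pi_Y$ is smaller. Since $2\sum_j(16j^2)^{-1}<1/4$, some piece $U$ has probability at least $\eps:=(16j^2)^{-1}$. Put $N=2^jD$. On all of $U$, a fixed one of $\pi_X,\pi_Y$ is at most $(2D_0/N)^{1/n}$. Choose $1\le k\le d-1$ so that $z_k$ is a vertex of the corresponding kind.

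Let $\rho=N^{1/(nd)}$. Given the walk up to $z_k$, the probability that $e_{k+1}$ lies in $U$ and has a prescribed color is at most $(2D_0/N)^{1/n}$. Therefore the event
\[
e_{k+1}\in U,\qquad|\xi(t_{k+1})-\xi(t_k)|\le\rho
\]
has probability at most $(2\rho+1)^{d-1}(2D_0/N)^{1/n}\lesssim N^{-1/(nd)}$. On the other hand, $\eps^d\gtrsim(\log N)^{-2d}$.

So, unless $N\lesssim1$, there is a walk that satisfies the conclusions of Lemma \ref{L:walk} with $\omega=\nu$ and has $|\xi(t_{k+1})-\xi(t_k)|>\rho$. For this walk, \eqref{E:walk1}, \eqref{E:good} and Proposition \ref{P:gi}(ii) give
\[
\exp\bigl(N^{1/(nd)}/d!\bigr)\lesssim2^{Cj}\eps^{-C}\lesssim N^{C}.
\]
Thus $N\lesssim1$ in either case, and $D\le N$.
\end{proof}

For Lemma \ref{L:walk} we need a multiplicity bound of a familiar kind (see \cite{DrM,DW}). Its proof is recalled in Section \ref{S:gi}.

\begin{lemma}\label{L:mult}
The map $t\mapsto\sum_i(-1)^i\gamma(t_i)$ is at most $d!$-to-one on the set of tuples in $I^d$ with distinct entries.
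\end{lemma}

\begin{proof}[Proof of Lemma \ref{L:walk}]
Write $\alpha_i=\alpha(e_i)\omega(t_i)$ and $\beta_i=\beta(e_i)\omega(t_i)$.

\emph{Step 1: ordering.} Let $\eta=\eps/(4d)$ and $U_d^\pm=U$. For $k=d-1,\dots,2$, let $U_k^\pm$ consist of those $e\in U_{k+1}^\pm$ such that, given $e_k=e$, the event
\[
e_{k+1}\in U_{k+1}^\pm,\qquad\pm(t_{k+1}-t_k)>0
\]
has probability at least $\eta$. Over each vertex $z_k$ we have discarded an extreme portion of $U_{k+1}^\pm$ of conditional probability at most $\eta$. Hence $P(U_2^+\cap U_2^-)\ge\eps/2$.

The edges $e_1,e_2$ are independent and identically distributed given $z_1$. By Cauchy--Schwarz and symmetry, with probability at least $\eps^2/8$ both lie in $U_2^+\cap U_2^-$ and $\alpha_1\le\alpha_2$. We continue the walk in the direction of $t_2-t_1$. Thus, with probability at least $\eps^2\eta^{d-2}/8$,
\begin{equation}\label{E:ordered}
e_1,\dots,e_d\in U,\qquad t_1,\dots,t_d\text{ are strictly monotone},\qquad\alpha_1\le\alpha_2 .
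\end{equation}

\emph{Step 2: two averages.} The variable $(z_0,t_1,\dots,t_d)$ has density
\[
\prod_{i=1}^dP(e_i)\Big/\prod_{k=1}^{d-1}P(z_k).
\]
Put $R=|J_\gamma(t)|\prod_{k=0}^dP(z_k)/\prod_{i=1}^dP(e_i)$. Since $z_d=z_0-\sum_i(-1)^{d-i}\gamma(t_i)$, Lemma \ref{L:mult} and a change of variables give
\[
\E R\le\iint P(z_0)P(z_d)|J_\gamma(t)|\,dt\,dz_0\le d!.
\]

Next put $\phi_i=P(e_i)/\omega(t_i)$, and
\[
\ell_k=P(z_k)/\phi_k,\qquad\ell_k'=P(z_k)/\phi_{k+1},\qquad h_k=|M(t_{k+1})-M(t_k)|,
\]
whenever the indices make sense. Thus $(\ell_k,\ell_k')$ is $(\alpha_k,\alpha_{k+1})$ at an $x$-vertex and $(\beta_k,\beta_{k+1})$ at a $y$-vertex. Fix $1\le k\le d-1$ and condition on $z_k$. Then $M(t_k)$ and $M(t_{k+1})$ are independent with a common density $\varrho$, whose values at these two points are $1/\ell_k$ and $1/\ell'_k$. For $0<\tau<1$, the conditional expectation of $(\ell_k^\tau(\ell_k')^{1-\tau}/h_k)^{1/2}$ is therefore
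\[
\iint\varrho(u)^{1-\tau/2}\varrho(u')^{(1+\tau)/2}|u-u'|^{-1/2}\,du\,du'\le C_\tau,
\]
by the Hardy--Littlewood--Sobolev inequality.

Only finitely many values of $\tau$, depending on $d$, occur below. By Markov's inequality, with probability at least $c\eps^d$ we have \eqref{E:ordered} together with
\begin{equation}\label{E:markov}
R\lesssim\eps^{-d},\qquad\ell_k^\tau(\ell_k')^{1-\tau}\lesssim\eps^{-2d}h_k\quad(1\le k\le d-1)
\end{equation}
for all these $\tau$. We work on this event.

If $d$ is even, then $\prod\alpha_i$ is the product of the $\ell_k\ell_k'$ over the $x$-vertices. If $d$ is odd, there is an extra factor $\alpha_1$, and we use $\alpha_1\alpha_2\alpha_3\le\ell_2^2\ell_2'$. In both cases \eqref{E:markov} gives \eqref{E:walk2}.

\emph{Step 3: an identity.} Let $m=(\binom d2+1)/d\ge1$ and $V=V(M(t_1),\dots,M(t_d))$. From the definitions,
\[
\D(e_i)^{1/d}=|L_\gamma(t_i)|^{1/d}\omega(t_i)^{-(d+1)/2}\phi_i^{1/d}\alpha_i^m\beta_i .
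\]
Also $P(z_k)=(\ell_k\phi_k)^{k/d}(\ell_k'\phi_{k+1})^{(d-k)/d}$ for $0\le k\le d$, where factors with exponent zero are omitted. In the product over $k$, each $\phi_i$ has exponent $1+1/d$. Consequently
\begin{equation}\label{E:identity}
Q_\omega(t)\prod_{i=1}^d\D(e_i)^{1/d}=\frac RV\cdot\frac{\prod_{i=1}^d\alpha_i^m\beta_i}{\prod_{k=0}^d\ell_k^{k/d}(\ell_k')^{(d-k)/d}} .
\end{equation}

Group the last fraction by vertices. For $1\le k\le d-1$, the vertex $z_k$ contributes
\[
\ell_k^{(d-k)/d}(\ell_k')^{k/d}\quad\text{($y$-vertex)},\qquad\ell_k^{m-k/d}(\ell_k')^{m-(d-k)/d}\quad\text{($x$-vertex)}.
\]
All these exponents are positive. The vertex $z_d$ contributes $1$, and so does $z_0$ if $d$ is even. If $d$ is odd, $z_0$ contributes $\alpha_1^{m-1}\le\ell_2^{m-1}$, which we include in the contribution of $z_2$.

By \eqref{E:markov}, the right side of \eqref{E:identity} is at most $C\eps^{-C}V^{-1}\prod_{k=1}^{d-1}h_k^{w_k}$. Here $w_k=1$ at $y$-vertices and $w_k=2m-1=d-2+2/d$ at $x$-vertices, except that $w_2=3m-2$ when $d$ is odd.

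\emph{Step 4: the Vandermonde determinant.} It remains to show that $\prod h_k^{w_k}\le V$. Direct calculation gives
\[
\sum_kw_k=\binom d2,\qquad w_k\ge1,\qquad w_k+w_{k+1}\ge d-1,\qquad w_1,w_{d-1}\le d-1 .
\]
It follows that any $r$ consecutive weights have sum at least $r(r+1)/2$. Indeed, for $r\ge d-2$ this follows from the first and last properties. For $r\le d-3$ it follows from the middle two, by pairing adjacent weights. Splitting an arbitrary $S\subset\{1,\dots,d-1\}$ into maximal runs, we obtain
\[
\sum_{k\in S}w_k\ge\#\bigl\{(i,j):i<j,\ \{i,\dots,j-1\}\subset S\bigr\}.
\]
By homogeneity we may assume that all $h_k\le1$. Take $S=\{k:h_k<e^{-u}\}$ and integrate over $u>0$. This gives
\[
\prod_kh_k^{w_k}\le\prod_{i<j}\max_{i\le k<j}h_k\le V,
\]
where the last step uses the monotonicity of the $t_i$.
\end{proof}

\section{Rough curves and general measures}\label{S:rough}

\begin{proof}[Proof of Corollary \ref{C:zeros}]
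Apart from finitely many points, $I$ is a union of $O(N+1)$ intervals on each of which every $L_\gamma^j$ vanishes either nowhere or identically. Suppose that some $L_\gamma^j$ vanishes identically on such an interval. Then every subinterval contains a smaller one on which $\gamma_1',\dots,\gamma_j'$ are linearly dependent, so $\lambda_\gamma\equiv0$ there. On the other intervals, use Proposition \ref{P:smooth} and monotone convergence.
\end{proof}

We will use the following theorem of B\'ar\'any, Matou\v sek and P\'or \cite[Theorem 1.1]{BMP}: every $(j+1)$-crossing curve in $\R^j$, defined on a closed interval, can be subdivided into at most $C_j$ convex curves. (The case $j=1$ is elementary.) The projection to $\R^{j-1}$ of a convex curve in $\R^j$ is $j$-crossing, so the theorem can be iterated. Hence a $(d+1)$-crossing curve on a compact interval splits into $O(1)$ arcs on which
\begin{equation}\label{E:flag}
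(\gamma_1,\dots,\gamma_j)\text{ is convex in }\R^j\text{ for every }1\le j\le d .
\end{equation}

\begin{proposition}\label{P:rough}
Let $I$ be compact, and let $\gamma$ be continuous and satisfy \eqref{E:flag}. If $\mu(I')\le A|\ch\gamma(I')|^\sigma$ for all sufficiently short nondegenerate intervals $I'\subset I$, then $\|\gamma_*\mu\|_*\lesssim A$.
\end{proposition}

\begin{proof}
Note that an upper bound on $\|\cdot\|_*$ passes to weak limits of positive measures supported in a fixed compact set.

Partition $I$ into short consecutive intervals $I_0,\dots,I_{n-1}$. A simplex of maximal volume with vertices in $\gamma(\overline{I_k})$ has volume $\gtrsim|\ch\gamma(I_k)|$, since every point of the arc has barycentric coordinates in $[-1,1]$. We may therefore choose $d+1$ parameters in the interior of $I_k$ whose images span a simplex $\Delta_k$ with $|\Delta_k|\gtrsim|\ch\gamma(I_k)|$. List all the vertices in the order of their parameters as $v_0,v_1,\dots$. Thus $\Delta_k$ has the vertices $v_i$ with $i$ in the block $B_k=\{k(d+1),\dots,k(d+1)+d\}$.

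For any $c_i>0$, consider the rational curve
\[
\Gamma(s)=\frac{\sum_ic_is^iv_i}{\sum_ic_is^i},\qquad s>0 .
\]
Let $F$ be a nonconstant affine function of the first $j$ coordinates. By \eqref{E:flag}, the sequence $F(v_i)$ is not identically zero and has at most $j$ sign changes. By Descartes' rule of signs, $F\circ\Gamma$ has at most $j$ positive zeros, counted with multiplicity. If $L_\Gamma^j(s)=0$, then some such $F\circ\Gamma$ would vanish to order $j+1$ at $s$. So no $L_\Gamma^j$ vanishes, and Proposition \ref{P:smooth} applies to $\Gamma$.

We now let the weights degenerate, as in \cite{GSZ}. Take $c_i=R^{-\varphi(i)}$, where $\varphi(i+1)-\varphi(i)$ equals $k$ if $i,i+1\in B_k$, and equals $k+\frac12$ if $i=\max B_k$. Then $ki-\varphi(i)$ attains its maximum in $i$ exactly on $B_k$. As $R\to\infty$, it follows that
\[
\Gamma(R^ku)\longrightarrow\Sigma_k(u):=\frac{\sum_{l=0}^du^lv_{k(d+1)+l}}{\sum_{l=0}^du^l}\qquad\text{in }C^d([1,2]).
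\]
The intervals $[R^k,2R^k]$ are disjoint for $R>2$. Hence $\|\sum_k\lambda_k\|_*\lesssim1$, where $\lambda_k$ is affine arclength measure on $\Sigma_k([1,2])$.

Each $\Sigma_k$ is the image of one fixed curve with nonvanishing torsion under an affine map taking the standard simplex to $\Delta_k$. So $\lambda_k$ has total mass $|\lambda_k|=c|\Delta_k|^\sigma$, and $\mu(I_k)\lesssim A|\lambda_k|$. Therefore
\[
\Bigl\|\sum_k\mu(I_k)\frac{\lambda_k}{|\lambda_k|}\Bigr\|_*\lesssim A .
\]
Since $\lambda_k$ is supported in $\ch\gamma(I_k)$, these measures converge weakly to $\gamma_*\mu$ as the mesh tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
In (i), the third quantity is at most the second, which is controlled by the first by \eqref{E:nec}. For the remaining inequality, and for (ii), we may assume that $I$ is compact, by monotone convergence. After subdividing, we may also assume \eqref{E:flag}. Then (i) follows from Proposition \ref{P:rough}.

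For (ii), taking finite differences shows that
\[
\det\bigl(\gamma(t+kh)-\gamma(t)\bigr)_{k=1}^d=h^{1/\sigma}\bigl(L_\gamma(t)+o(1)\bigr)\qquad(h\to0),
\]
uniformly in $t$. Hence, for each $\eta>0$, the measure $\chi_{\{|L_\gamma|\ge\eta\}}\lambda_\gamma\,dt$ satisfies the hypothesis of Proposition \ref{P:rough} with $A\lesssim1$. Let $\eta\to0$.
\end{proof}

\section{The restricted X-ray transform}\label{S:xray}

We use the endpoint multilinear Kakeya theorem \cite{Gu} in its affine-invariant form (\cite{BG}; see \cite[Theorem 1]{CV}). For neighborhoods $T$ of radius $\delta$ of lines in $\R^{d+1}$, with unit directions $v_T$ and weights $c_T\ge0$, it states that
\[
\int\Bigl(\sum_{T_0,\dots,T_d}|\det(v_{T_0},\dots,v_{T_d})|\prod_{i=0}^dc_{T_i}\chi_{T_i}\Bigr)^{1/d}\lesssim\delta^{d+1}\Bigl(\sum_Tc_T\Bigr)^{(d+1)/d}.
\]

\begin{proof}[Proof of Theorem \ref{T:xray}]
For the lower bound, let $K$ be a convex body and $y_0\in K$. Let $f$ be the indicator of
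\[
\{(s,w):0\le s\le1,\ w-sy_0\in2(K-K)\}.
\]
Then $Xf\ge1$ on $(K-K)\times K$, and $s_d/r_d-1=\sigma$. This gives the claim.

For the upper bound, assume $[\mu]<\infty$. Then $\mu$ is locally finite and vanishes on hyperplanes. Let $0\le g\in C_c(\R^{2d})$ and $G=g^{s_d'}=g^{(d+2)/2}$. For $z=(s,w)$ write $G_z(y)=G(w-sy,y)$ and $\hat y=(1,y)$, and set
\[
W(z)=\int|\det(\hat y_0,\dots,\hat y_d)|\prod_{i=0}^dG_z(y_i)\,d\mu(y_i).
\]
By approximation and Fatou's lemma, the sums in the Kakeya inequality may be replaced by integrals against the measure $G\,dx\,d\mu(y)$ on lines. A tube in the direction $\hat y$ meets each hyperplane $s=\text{const}$ in a set of measure $c\delta^d|\hat y|$. Letting $\delta\to0$, we obtain
\begin{equation}\label{E:kakeya}
\int W^{1/d}\,dz\lesssim\|G\|_{L^1(dx\,d\mu)}^{(d+1)/d}.
\end{equation}

Fix $z$ with $G_z\mu\ne0$. The zonoid with support function $v\mapsto\int|v\cdot\hat y|G_z\,d\mu$ has nonempty interior and volume $cW(z)$. By John's theorem, there is an invertible matrix $B$ with
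\[
\int|B\hat y|G_z\,d\mu\lesssim1,\qquad|\det B|^{-1}\sim W(z).
\]
Write $|B\hat y|^2=\rho^2+|B'(y-y_*)|^2$, where $B'$ is a $d\times d$ matrix and $\rho|\det B'|=|\det B|$. The set $\{y:|B\hat y|\le2^k\rho\}$ lies in an ellipsoid of volume $\lesssim2^{kd}\rho^{d+1}/|\det B|$. Since $(d+1)\sigma=2/d$ and $d\sigma<2/d$, summation over $k\ge0$ gives
\[
\int|B\hat y|^{-2/d}\,d\mu\lesssim[\mu]\,|\det B|^{-\sigma}.
\]
By H\"older's inequality,
\begin{align*}
X^*g(z)=\int G_z^{\frac2{d+2}}\,d\mu&\le\Bigl(\int|B\hat y|G_z\,d\mu\Bigr)^{\frac2{d+2}}\Bigl(\int|B\hat y|^{-2/d}\,d\mu\Bigr)^{\frac d{d+2}}\\
&\lesssim[\mu]^{1/s_d}W(z)^{1/(dr_d')}.
\end{align*}
Now \eqref{E:kakeya} yields $\|X^*g\|_{r_d'}\lesssim[\mu]^{1/s_d}\|g\|_{s_d'}$.
\end{proof}

\section{Monomial-like curves}\label{S:mono}

Let $\Gamma(t)=\gamma(e^{-t})$. We quote \cite[Proposition 5.1]{DS}: on some half-line $[t_*,\infty)$ the torsion $L_\Gamma$ has no zeros, and
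\begin{equation}\label{E:expgi}
|J_\Gamma(t)|\gtrsim\prod_i|L_\Gamma(t_i)|^{1/d}\prod_{i<j}|t_i-t_j|\,e^{c(a_d-a_1)|t_i-t_j|}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:mono}]
Take $\delta=e^{-t_*-1}$. In the new parameter, $T_\gamma^\theta$ is convolution with $\lambda_\Gamma^\theta\,dt$ along $\Gamma$. Rescaling $t$ extracts the factor $(a_d-a_1)^{\theta-1}$ and respects \eqref{E:expgi}. So we may assume that $a_d-a_1=1$. Put $p=p_d/\theta$ and $q=q_d/\theta$. Constants may now depend on $\theta$.

For the upper bound, restrict $t$ to a compact interval, and take $f,g$ bounded and compactly supported in Lemma \ref{L:reduce}. With $b=(1-\theta)/(\sigma\theta)$, we have $\D\alpha^b\ge(\Lambda/16)^{1/(\sigma\theta)}$ on a set $U$ of probability at least $1/2$. Apply Lemma \ref{L:walk} with $\omega=1$. By \eqref{E:walk1}, \eqref{E:walk2} and \eqref{E:expgi},
\[
\Lambda^{1/(\sigma\theta)}\lesssim e^{-c|t_d-t_1|}|t_d-t_1|^b\lesssim1 .
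\]

For the lower bound, note that the norm is unchanged by invertible linear maps of $\R^d$. After such maps, $\Gamma(\,\cdot+t_0)$ converges in $C^d([0,1])$ to $\Gamma_0(t)=(e^{-a_it})_i$ as $t_0\to\infty$. So it suffices to treat $\Gamma_0$ on $[0,1]$.

Let $\bar a=\frac1d\sum a_i$. After another linear map, $\Gamma_0'(t)=e^{-\bar at}v(t)$, where
\[
\prod_i\bigl(\tfrac d{dt}+a_i-\bar a\bigr)v=0
\]
and $(v,v',\dots,v^{(d-1)})(0)$ is the identity matrix. Since $|a_i-\bar a|\le1$, we have $|v|\lesssim1$ on $[0,1]$. The Wronskian of $v$ is identically $1$, so $\lambda_{\Gamma_0}^\theta=e^{-\bar at/p}$.

Let $g$ be the indicator of a ball of small radius $\eps$ about the origin. The adjoint operator applied to $g$ is $\gtrsim\eps\lambda_{\Gamma_0}(t)^\theta/|\Gamma_0'(t)|$ within distance $\eps/2$ of $-\Gamma_0(t)$. Integrating over a tubular neighborhood, we see that its $L^{p'}$ norm is at least a constant times
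\[
\eps^{1+(d-1)/p'}\bigl\|\lambda_{\Gamma_0}^\theta|\Gamma_0'|^{-1/p}\bigr\|_{L^{p'}[0,1]}=\eps^{d/q'}\bigl\||v|^{-1/p}\bigr\|_{L^{p'}[0,1]}\gtrsim\|g\|_{q'}.\qedhere
\]
\end{proof}

\section{Proofs of the geometric inequalities, and an example}\label{S:gi}

For nonnegative functions $W_1,\dots,W_{d-1}$, define $\mathcal I_1=1$ and, for $t_1<\dots<t_k$,
\[
\mathcal I_k(t_1,\dots,t_k)=\int_{t_1}^{t_2}\!\cdots\int_{t_{k-1}}^{t_k}\mathcal I_{k-1}(s)\prod_{i=1}^{k-1}W_{k-1}(s_i)\,ds_{k-1}\cdots ds_1 .
\]
If $\gamma\in C^d$ and all the $L_\gamma^j$ are positive, then
\begin{equation}\label{E:J}
J_\gamma(t)=\mathcal I_d(t)\prod_{i=1}^dA_d(t_i),\qquad\text{with }W_k=A_k .
\end{equation}
This identity is from \cite{DW}; for $C^d$ curves see \cite[(6.2), (6.3)]{DS}.

Say that a set $S\subset[0,1]$ is \emph{$\kappa$-dense at $t$} if $|S\cap I'|\ge\kappa|I'|$ for every interval $I'\subset[0,1]$ with endpoint $t$. We will use the following consequence of the covering lemma for intervals with overlap two. If $G$ is an interval, then
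\begin{equation}\label{E:cover}
\bigl|\{s\in S:s\text{ is an endpoint of some }I'\subset G\text{ with }|S\cap I'|<\eta|I'|\}\bigr|\le2\eta|G| .
\end{equation}

\begin{lemma}\label{L:dense}
Let $S$ be $\kappa$-dense at an endpoint $t$ of an interval $G\subset[0,1]$, where $0<\kappa\le1$. There is $S'\subset S\cap G$ with $|S'|\ge\kappa|G|/4$ such that every $s\in S'$ is at distance at least $\kappa|G|/8$ from the endpoints of $G$, and $S$ is $(\kappa^3/128)$-dense at $s$.
\end{lemma}

\begin{proof}
Remove from $S\cap G$ the set in \eqref{E:cover} with $\eta=\kappa/4$, and the points within $\kappa|G|/8$ of an endpoint. The remainder $S'$ has measure at least $\kappa|G|/4$.

Let $I'$ have an endpoint $s\in S'$. If $I'\subset G$, then $|S\cap I'|\ge\kappa|I'|/4$. Otherwise $|I'\cap G|\ge\kappa|G|/8$, so $|S\cap I'|\ge\kappa^2|G|/32$. This suffices when $|I'|\le4|G|/\kappa$. If $I'$ is longer, move its endpoint from $s$ to $t$. This gives
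\[
|S\cap I'|\ge\kappa(|I'|-|G|)-|G|\ge\kappa|I'|/2.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:chain}
Let $1\le k\le d$, and let $t_1,\dots,t_k\in[0,1]$ be distinct. Suppose that $S_i$ is $\kappa$-dense at $t_i$, and that $W_l\ge e^{z_{l,i}}$ on $S_i$ for $l<k$. Let $H_1\subset\dots\subset H_k=\{1,\dots,k\}$, with $\#H_l=l$. Then, with the $t_i$ arranged in increasing order,
\[
\mathcal I_k(t)\gtrsim\kappa^{C}V(t)\exp\Bigl(\sum_{l=1}^{k-1}\sum_{i\in H_l}z_{l,i}\Bigr).
\]
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=1$ being trivial. Relabel so that $t_1<\dots<t_k$, and let $H_k\setminus H_{k-1}=\{r\}$. Assign the gap $G_i=[t_i,t_{i+1}]$ to its endpoint $t_i$ if $i<r$, and to $t_{i+1}$ if $i\ge r$. This matches the gaps with the elements of $H_{k-1}$.

Apply Lemma \ref{L:dense} to each gap and the set $S_j$ belonging to its assigned endpoint $t_j$. In the definition of $\mathcal I_k$, restrict $s_i$ to the resulting subset of $G_i$. On this domain the inductive hypothesis applies to $\mathcal I_{k-1}(s)$, with density $\kappa^3/128$, and
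\[
\prod_iW_{k-1}(s_i)\ge\exp\Bigl(\sum_{j\in H_{k-1}}z_{k-1,j}\Bigr).
\]
Moreover, $s_j-s_i\ge\frac\kappa8(t_{j+1}-t_i)$ for $i<j$, and the domain has measure at least $\prod_i\frac\kappa4(t_{i+1}-t_i)$. The lemma follows, because
\[
\prod_{i<j\le k-1}(t_{j+1}-t_i)\prod_{i\le k-1}(t_{i+1}-t_i)=V(t).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:gi}]
The definition of the colors gives
\begin{equation}\label{E:L}
L_\gamma(t)^{1/d}\sim A_d(t)\,\nu(t)^{(d-1)/2}\exp\Bigl(\sum_{k=1}^{d-1}\tfrac kd\,\xi_k(t)\Bigr).
\end{equation}

For (i), we have $A_k\ge e^{\zeta_k}\omega$ on all of $I$, for $k<d$. If every $W_k$ equals $\omega$, the substitution $u=M(s)$ and induction show that $\mathcal I_k(t)=c_kV(M(t_1),\dots,M(t_k))$. Therefore, with $W_k=A_k$,
\[
\mathcal I_d(t)\gtrsim\exp\Bigl(\sum_{k<d}k\zeta_k\Bigr)V(M(t_1),\dots,M(t_d)).
\]
Now use \eqref{E:J} and \eqref{E:L}.

For (ii) and (iii), change variables by the distribution function of $\nu$. This replaces $I$ by $[0,1]$, $\nu$ by Lebesgue measure, and $W_k=A_k$ by $A_k/\nu$. By \eqref{E:cover}, the points of $S_\zeta$ at which $\kappa<\nu(S_\zeta)/16$ have measure at most $\nu(S_\zeta)/8$. Summing over $\zeta$ proves (iii).

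For (ii), apply Lemma \ref{L:chain} with $k=d$, $S_i=S_{\xi(t_i)}$, $z_{l,i}=\xi_l(t_i)$, and $\kappa=\min_i\kappa(t_i)$, which we may assume is positive. We are free to choose the chain $H$ that maximizes
\[
Z(H)=\sum_{l<d}\sum_{i\in H_l}\xi_l(t_i).
\]
The mean of $Z$ over the $d!$ chains is $\sum_{l<d}\frac ld\sum_i\xi_l(t_i)$. The maximum exceeds the mean by at least $(\max Z-\min Z)/d!$. For any $l<d$ and $i\ne j$, there are two chains that differ only by exchanging $i$ for $j$ in $H_l$. Hence $\max Z-\min Z\ge|\xi_l(t_i)-\xi_l(t_j)|$. Combining this with \eqref{E:J} and \eqref{E:L} proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:mult}]
Suppose that $t$ and $t'$ have the same image. Then $\int_I\varphi\gamma'=0$, where
\[
\varphi(s)=\sum_i(-1)^i\bigl(\chi_{\{s<t_i\}}-\chi_{\{s<t_i'\}}\bigr).
\]
This step function is integer valued and compactly supported, with total variation at most $2d$. So it changes sign at most $d-1$ times.

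If $\varphi\not\equiv0$, split $I$ into consecutive intervals $I_1,\dots,I_d$ on each of which $\varphi$ has one sign and nonzero integral. Then
\[
\det\Bigl(\int_{I_i}|\varphi|\gamma'\Bigr)_{i=1}^d=\int_{I_1\times\dots\times I_d}J_\gamma(s)\prod_i|\varphi(s_i)|\,ds\ne0 ,
\]
which contradicts $\int\varphi\gamma'=0$. So $\varphi\equiv0$, and $t'$ is a permutation of $t$.
\end{proof}

\subsection*{A 4-crossing example}
Let $d=2$, let $t_i=i/(n+1)$ for $1\le i\le n$, and take $\eps>0$ sufficiently small in terms of $n$. Let $\gamma(t)=(t,\varphi(t))$ on $[0,1]$, where $\varphi$ is Lipschitz, $\varphi(0)=0$, and
\[
\varphi'(t)=2+t-t_i\ \text{ on }G_i=[t_i,t_i+\eps],\qquad\varphi'(t)=t\ \text{ elsewhere}.
\]

Fix a slope $s$. The function $\varphi(t)-st$ is strictly increasing for $t\ge s$. For $t\le s$ it is strictly decreasing outside the $G_i$. On each $G_i$ it is strictly convex and rises by at most $3\eps$, while between consecutive $G_i$ it falls by $\gtrsim n^{-2}$. The rising pieces in $\{t\le s\}$ therefore have disjoint ranges, so each value is taken at most three times there. Thus $\gamma$ is $4$-crossing.

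Let $\mu$ be the image under $\gamma$ of Lebesgue measure on $\bigcup G_i$. This is affine arclength on $n$ translates of one parabolic arc. A convex set that meets three of the arcs has area $\gtrsim n^{-3}$ and $\mu$-measure at most $n\eps\le n^{-1}$. For a convex set meeting at most two arcs, we use Oberlin's condition for the parabola. Hence $[\mu]\lesssim1$.

However, let $K$ be the convex hull of one arc, so that $|K|\sim\eps^3$. Then $\mu*\chi_{K-K}\ge\eps$ on $n$ disjoint translates of $K$. Therefore $\|\mu\|_*\gtrsim n^{1/3}$, and Theorem \ref{T:main}(i) fails for $4$-crossing plane curves.

\end{document}
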